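\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bK}{\mathbf K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\OC}{\mathcal{OC}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rank}{rank}

\title{Degenerate Liouville manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit Liouville manifolds whose open-closed map misses the unit of symplectic cohomology, so that no family of exact Lagrangians satisfies Abouzaid's generation criterion. The four-dimensional manifolds attached to suspension Anosov flows have this property. Cieliebak, Lazarev, Massoni and Moreno had reached this conclusion conditionally on a generation statement. We also give examples with connected boundary in every even dimension at least four. Like the contraction principle of Arnaud, Humili\`ere and Viterbo, the proof uses the conformal rescaling of actions. It shows that, when the criterion holds, a closed weakly exact Lagrangian which returns to its Hamiltonian isotopy class under the Liouville flow must be exact.
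\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This article concerns the two main Floer theoretic invariants of a Liouville manifold $X$, its wrapped Fukaya category $\cW(X)$ and its symplectic cohomology $SH^*(X)$. They are related by the open-closed map
\[\OC\colon HH_*(\cW(X))\longrightarrow SH^*(X).\]
Following Ganatra \cite{Ga}, one calls $X$ \emph{non-degenerate} when the unit lies in the image of $\OC$. Much of the structure theory rests on this hypothesis. Abouzaid \cite{Ab} showed that it provides finitely many split-generators. Ganatra \cite{Ga} showed that it makes $\cW(X)$ homologically smooth and $\OC$ an isomorphism, a relation anticipated by Seidel \cite{Se02}.

All Weinstein manifolds are non-degenerate \cite{CDGG,GPS}. Whether the same holds for all Liouville manifolds has, to our knowledge, remained open. The classical non-Weinstein examples are those of McDuff \cite{Mc}, Geiges \cite{Ge} and Mitsumatsu \cite{Mi}, which come from three-dimensional Anosov flows; see \cite{BM,BoC} for recent work on how these structures depend on the flow. Their Floer theory was studied by Cieliebak, Lazarev, Massoni and Moreno \cite{CLMM}. They proved that $\OC$ misses the unit on the subcategory spanned by the Lagrangian cylinders over closed orbits. As they point out, $\OC$ would fail to be an isomorphism if these cylinders split-generated $\cW(X)$, which they leave open. The obstacle they identify is that a general Lagrangian meets the skeleton in loops which need not converge to closed orbits under the flow.

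Our purpose is to answer the question in the negative, with no information on generators. We use the rescaling of actions that underlies the work of Arnaud, Humili\`ere and Viterbo on Birkhoff attractors \cite{AHV}. A conformally symplectic map multiplies all actions by a constant. It is therefore a contraction for the spectral distance on exact Lagrangians, and has exactly one fixed point in the completion of each Floer class that it preserves.

We work with non-exact Lagrangians. There the spectral distance is not available, but the rescaling of actions survives as the substitution $q\mapsto q^{a}$ in the Novikov field, which is again a contraction. If $X$ is non-degenerate, a closed Lagrangian is described by finitely many Novikov series, and the Liouville flow acts on this description by the substitution. Uniqueness of the fixed point then forces a periodic Lagrangian to be exact. Anosov suspensions contain a periodic torus which is not.

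\medskip
Here are the precise statements. A Liouville manifold $(X,\lambda)$ is the completion of a Liouville domain. We set $\omega=d\lambda$ and denote by $\rho^s$ the Liouville flow, so that $(\rho^s)^*\lambda=e^s\lambda$. We say that $X$ is \emph{degenerate} over a ring if, with these coefficients, the unit is not in the image of $\OC$.

Let $A\in SL(2,\Z)$ have eigenvalues $e^{\nu},e^{-\nu}$ with $\nu>0$. Choose linear coordinates $(x_1,x_2)$ on the universal cover of $\T^2$ which diagonalize $A$, and let $(p_1,p_2)$ be the dual coordinates. The cotangent lift of $A$ reads
\[(x_1,x_2,p_1,p_2)\longmapsto(e^{\nu}x_1,\,e^{-\nu}x_2,\,e^{-\nu}p_1,\,e^{\nu}p_2),\]
and we put
\[V_A=\{(x,p)\in T^*\T^2 : p_1>0\}/\langle A\rangle,\qquad \lambda=p_1dx_1+p_2dx_2 .\]
This is the Liouville manifold of Geiges and Mitsumatsu for the suspension of $A$. It is the completion of the \emph{torus bundle domain} of \cite{CLMM}.

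\begin{thm}\label{th:main}
The Liouville manifold $V_A$ is degenerate over every field and over $\Z$. In particular its open-closed map is not surjective.
\end{thm}

The boundary of $V_A$ is disconnected, but this is not the cause of the phenomenon.

\begin{thm}\label{th:all}
For every $n\geq2$ there is a Liouville manifold of dimension $2n$, with connected contact boundary, which is degenerate over every field and over $\Z$.
\end{thm}

Both results are proved in Section \ref{sec:examples}. They follow from a rigidity statement, proved in Section \ref{sec:periodic}.

\begin{thm}\label{th:periodic}
Let $X$ be non-degenerate over a field $k$. Let $L\subset X$ be a closed connected Lagrangian, oriented and spin if $\operatorname{char}k\neq2$, such that $\omega(\pi_2(X,L))$ is a discrete subgroup of $\R$. If $\rho^s(L)$ is Hamiltonian isotopic to $L$ for some $s\neq0$, then $L$ is exact.
\end{thm}

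This has a consequence for dissipative dynamics, where invariant submanifolds were studied in \cite{AF}. Let $Z$ denote the Liouville vector field.

\begin{cor}\label{cor:damped}
Let $X$ be a Weinstein manifold and $\phi$ the time-one map of a damped Hamiltonian vector field $X_{H_t}-\alpha Z$ with $\alpha\neq0$. Every closed connected Lagrangian $L$ with $\phi(L)=L$ and $\omega(\pi_2(X,L))$ discrete is exact.
\end{cor}

\begin{rems}
\begin{enumerate}
\item We do not decide whether the orbit cylinders split-generate $\cW(V_A)$, or whether $\cW(V_A)$ is homologically smooth. Our argument also does not reach Anosov flows other than suspensions.
\item Besides \cite{AHV}, we borrow several ideas. The generation criterion was applied to closed non-exact Lagrangians by Ritter and Smith \cite{RS} and by Abouzaid and Diogo \cite{AD}. Floer data are rescaled by the Liouville flow in \cite{AS}. Ranks of Floer groups are studied in algebraic or analytic families by Seidel \cite{Se14} and Kartal \cite{Ka}. The proof of Proposition \ref{prop:poly} is the classical argument for fields of definition.
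\end{enumerate}
\end{rems}

\section{Preliminaries on the wrapped Fukaya category}\label{sec:prelim}

\subsection{Basic definitions and notation}

Fix a field $k$. The Novikov field is
\[\Lambda=\Big\{\sum_{i\geq0}a_iq^{r_i}\ :\ a_i\in k,\ r_i\in\R,\ r_i\to+\infty\Big\}.\]
Its valuation $\val$ is the smallest exponent with non-zero coefficient. We write $\Aut(\Lambda/k)$ for the group of field automorphisms of $\Lambda$ fixing $k$ pointwise.

We use two kinds of objects.
\begin{itemize}
\item An \emph{exact brane} is a properly embedded Lagrangian $K$, tangent to $Z$ outside a compact set, together with a primitive of $\lambda|_K$.
\item A \emph{compact brane} is a closed connected Lagrangian $L$ with $\omega(\pi_2(X,L))=0$, together with a rank one $k$-local system. The local system is trivial unless we write the brane as a pair $(L,E)$.
\end{itemize}
If $\operatorname{char}k\neq2$, branes are also oriented and spin, and complexes are $\Z/2$-graded. In characteristic $2$ we impose no such condition and complexes are ungraded. The category $\cW(X)$ is the $k$-linear category of exact branes.

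\subsection{Floer theory over the Novikov field}

Let $\mathcal S$ be a finite family of branes, with repetitions allowed. A choice of Floer data defines a cohomologically unital $A_\infty$-category $\cW(\mathcal S)$ over $\Lambda$. We use the model with Hamiltonians linear at infinity of Abouzaid and Seidel \cite{AS}, as extended to non-exact Lagrangians by Ritter and Smith \cite{RS}. As in \cite{Se08}, the data may depend, on a compact subset of $X$, on the members of $\mathcal S$ involved.

The results of \cite{RS} are stated for monotone Lagrangians. That hypothesis serves to control holomorphic spheres and discs, and here none exist, for any compatible almost complex structure. In the examples of Section \ref{sec:examples} we even have $\pi_2(X)=\pi_2(X,L)=0$.

Morphism spaces have bases, whose elements we call \emph{generators}, indexed by non-degenerate Hamiltonian chords of weights $w=1,2,\dots$. There are finitely many generators of each weight. An operation $\mu^d$ applied to given generators has outputs of bounded weight. Its coefficients count rigid solutions $u$ of a Floer equation, each with a sign, a holonomy and the factor $q^{e(u)}$, where $e(u)$ is the topological energy.

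Let $\partial'u$ be the part of the boundary of $u$ lying on compact branes. By Stokes' formula, $e(u)$ is the sum of $\int_{\partial'u}\lambda$ and of a signed sum of actions of the asymptotic chords. We absorb the second term by multiplying each generator by a power of $q$. From now on, $u$ therefore contributes
\begin{equation}\label{eq:weight}
\pm\,\mathrm{hol}(\partial'u)\;q^{\int_{\partial'u}\lambda}.
\end{equation}
In particular, \emph{the structure constants involving only exact branes lie in $k$}, and they are those of $\cW(X)$.

We write $HW$ for the cohomology of morphism spaces. The following proposition collects the known results that we use.

\begin{prop}\label{prop:floer}
\leavevmode
\begin{enumerate}
\item \textsc{(Extension)} Floer data on two families which agree on their intersection extend to their union.
\item \textsc{(Invariance)} Two members of $\mathcal S$ related by a compactly supported Hamiltonian isotopy of branes, possibly the constant one, are isomorphic in the cohomology category.
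\item \textsc{(Compact branes)} If $L$ is a compact brane, then $HW(K,L)$ is finite dimensional for every brane $K$. Moreover $HW((L,E),L)\cong H^*(L;E^\vee)\otimes_k\Lambda$.
\item \textsc{(Generation)} Let $\bK$ be a finite family of exact branes such that the restriction of $\OC$ to $\bK$ hits the unit. Then every compact brane $L$ is a retract of a twisted complex over $\bK$, in the homotopy category of twisted complexes over $\cW(\bK\cup\{L\})$.
\end{enumerate}
\end{prop}

For (1) and (2), see \cite[Chapter II]{Se08} and \cite{AS,RS}. In (3), wrapping at infinity does not affect a compact Lagrangian, and the isomorphism is Floer's computation \cite{Fl} with local coefficients. Item (4) is Abouzaid's criterion \cite[Theorem 1.1]{Ab}, in the form given in \cite{RS}.

A Hochschild cycle involves finitely many objects. Hence a family $\bK$ as in (4) exists whenever $X$ is non-degenerate.

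\subsection{Resolutions}

Fix a finite family $\bK$ of exact branes, with Floer data. Let $\cB$ be the resulting category over $k$, so that $\cW(\bK)=\cB\otimes_k\Lambda$. A twisted complex over $\bK$ is a finite sum $K_1[m_1]\oplus\dots\oplus K_r[m_r]$ of shifted members of $\bK$, with a strictly triangular differential
\[\delta=c_1y_1+\dots+c_Ny_N\]
satisfying the Maurer--Cartan equation. Each $y_j$ is a generator between two of the summands, and $c=(c_1,\dots,c_N)\in\Lambda^N$.

The Maurer--Cartan equation is a system of polynomial equations in $c$ with coefficients in $k$. So if $P$ is a twisted complex and $\theta\in\Aut(\Lambda/k)$, replacing $c$ by $\theta c$ gives a twisted complex $\theta P$.

\begin{defn}
A twisted complex $P$ over $\bK$ \emph{resolves} a compact brane $L$ if $P\cong L\oplus L[1]$ in the homotopy category of twisted complexes over $\cW(\bK\cup\{L\})$.
\end{defn}

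This does not depend on how the data are extended from $\bK$ to $\bK\cup\{L\}$. Indeed, two extensions fit into one choice of data on a family containing two copies of $L$, and these copies are isomorphic, by Proposition \ref{prop:floer}, (1) and (2). The same argument shows that the notion depends only on the Hamiltonian isotopy class of the brane $L$. It also shows that, if $P$ resolves $L'$ and $L$ is any compact brane, then
\begin{equation}\label{eq:rank}
\dim_\Lambda HW(P,L)=2\dim_\Lambda HW(L',L).
\end{equation}

The shifted copy of $L$ is there to avoid direct summands, by the following standard device.

\begin{lem}\label{lem:retract}
If $L$ is a retract of a twisted complex over $\bK$, then some twisted complex over $\bK$ resolves $L$.
\end{lem}

\begin{proof}
In a triangulated category, a retract $L$ of $Q$ gives a splitting $Q\cong L\oplus Q'$. The projector onto $Q'$ is represented by a closed endomorphism of $Q$. Its cone is a twisted complex over $\bK$, and is isomorphic to $L\oplus L[1]$.
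\end{proof}

\section{The Liouville flow as a contraction}\label{sec:contraction}

For $s\in\R$, define $\sigma_s\in\Aut(\Lambda/k)$ by
\[\sigma_s\Big(\sum a_iq^{r_i}\Big)=\sum a_iq^{e^sr_i}.\]
We have $\sigma_s\sigma_t=\sigma_{s+t}$. In Section \ref{sec:fixed} we draw the consequences of the fact that these maps are contractions. In Section \ref{sec:action} we show that they describe the action of the Liouville flow on resolutions.

\subsection{Fixed points}\label{sec:fixed}

\begin{lem}\label{lem:banach}
If $s\neq0$, the fixed field of $\sigma_s$ is $k$.
\end{lem}

\begin{proof}
Replacing $\sigma_s$ by its inverse, we may assume $s>0$. On $\mathfrak m=\{x\in\Lambda:\val x>0\}$, the formula $d(x,y)=1/\val(x-y)$ defines a complete metric, and
\[d(\sigma_sx,\sigma_sy)=e^{-s}d(x,y).\]
So $\sigma_s$ is a contraction of $\mathfrak m$, and $0$ is its only fixed point there.

Let $x\neq0$ be fixed by $\sigma_s$. Then $\val x=e^s\val x$, so $\val x=0$ and $x=a+x'$ with $a\in k$ and $x'\in\mathfrak m$. As $x'$ is also fixed, $x'=0$.
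\end{proof}

In \cite{AHV}, uniqueness makes the fixed point of one map invariant under further symmetries. The next statement plays this role for us.

\begin{prop}\label{prop:poly}
Let $s\neq0$, $c\in\Lambda^N$ and $F\in\Lambda[z_1,\dots,z_N]$. If $F(\sigma_{ns}c)=0$ for all $n\in\Z$, then $F(\theta c)=0$ for all $\theta\in\Aut(\Lambda/k)$.
\end{prop}

\begin{proof}
Let $I$ be the $\Lambda$-vector space of polynomials of degree at most $\deg F$ which vanish at all the points $\sigma_{ns}c$. Let $\sigma_s$ act on polynomials through their coefficients. Since
\[(\sigma_sG)(\sigma_{ns}c)=\sigma_s\big(G(\sigma_{(n-1)s}c)\big),\]
and similarly for $\sigma_{-s}$, we have $\sigma_sI=I$.

Order the monomials, and let $G_1,\dots,G_l$ be the basis of $I$ in reduced row echelon form. Then $\sigma_sG_1,\dots,\sigma_sG_l$ is also a basis of $I$ in reduced row echelon form. Such a basis is unique, so $\sigma_sG_j=G_j$ for all $j$. By Lemma \ref{lem:banach}, the $G_j$ have coefficients in $k$. Hence
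\[G_j(\theta c)=\theta(G_j(c))=0.\]
Since $F$ is a $\Lambda$-linear combination of the $G_j$, we get $F(\theta c)=0$.
\end{proof}

\subsection{Action on resolutions}\label{sec:action}

\begin{prop}\label{prop:flow}
If $P$ resolves $L$, then $\sigma_sP$ resolves $\rho^s(L)$ for every $s\in\R$.
\end{prop}

\begin{example}
Let $X=T^*(\R/\Z)$ and let $K$ be a fibre, so that $HW(K,K)=\Lambda[y^{\pm1}]$. The circle $\{p=a\}$ is, up to sign conventions, the cone of $y-q^{a}$. Applying $\sigma_s$ gives the cone of $y-q^{e^sa}$, which is the circle $\{p=e^sa\}$.
\end{example}

We first explain how $\rho^s$ transports Floer data. It sends an almost complex structure $J$ to $\rho^s_*J$, and a Hamiltonian $H$ to $e^sH\circ\rho^{-s}$, whose vector field is $\rho^s_*X_H$. A Hamiltonian which is linear at infinity is unchanged outside a compact set, and so is an exact Lagrangian brane. The contact type condition on $J$ is preserved. Thus data on $\mathcal S$ are sent to data on $\rho^s\mathcal S$.

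The map $u\mapsto\rho^s\circ u$ is a bijection between solutions. It preserves signs and holonomies, and multiplies $\int_{\partial'u}\lambda$ by $e^s$. By \eqref{eq:weight}, the map
\begin{equation}\label{eq:transport}
\cW(\mathcal S)\longrightarrow\cW(\rho^s\mathcal S),\qquad \sum c_jy_j\longmapsto\sum\sigma_s(c_j)\,\rho^s(y_j)
\end{equation}
is therefore a strict $\sigma_s$-semilinear isomorphism.

For a twisted complex $Q$ over $\bK$, let $Q^{(s)}$ be the twisted complex over $\rho^s\bK$ with the \emph{same} coefficients, each generator $y$ being replaced by $\rho^s(y)$. Then \eqref{eq:transport} sends $Q$ to $(\sigma_sQ)^{(s)}$. It remains to compare $Q^{(s)}$ with $Q$.

\begin{lem}\label{lem:small}
Let $P$ be a twisted complex over $\bK$. There is $\varepsilon>0$ with the following property. For $|s|<\varepsilon$, there are Floer data on the disjoint union of the families $\bK$ and $\rho^s\bK$, extending the given and the transported ones, for which
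\[\theta P\cong(\theta P)^{(s)}\qquad\text{for all }\theta\in\Aut(\Lambda/k).\]
\end{lem}

\begin{proof}
Let $\delta$ be the differential of $P$ and $r$ its number of summands. Choose a cocycle $\mathbf e\in\hom(P,P)$ representing the identity. There is $\mathbf h\in\hom(P,P)$ such that
\begin{equation}\label{eq:unit}
\mu^1_{\mathrm{Tw}}(\mathbf e)=0,\qquad \mu^2_{\mathrm{Tw}}(\mathbf e,\mathbf e)-\mathbf e=\mu^1_{\mathrm{Tw}}(\mathbf h).
\end{equation}
Let $Y$ be the finite set of generators occurring in $\delta$, $\mathbf e$ or $\mathbf h$. Since $\delta$ is strictly triangular, \eqref{eq:unit} involves only operations of $\cB$ with at most $3r$ inputs, all in $Y$. These have finitely many possible outputs. So \eqref{eq:unit} involves finitely many structure constants of $\cB$, which we call \emph{relevant}.

For $s=0$, the family $\bK\sqcup\rho^s\bK$ consists of two copies of $\bK$. Give each tuple of its members the data of the underlying tuple of members of $\bK$. These data are regular, and every structure constant equals that of the underlying tuple.

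As $s\to0$, the transported branes and data converge in the $C^\infty_{\mathrm{loc}}$ topology to the original ones. We choose the data for the tuples meeting both $\bK$ and $\rho^s\bK$ so that they also converge to those just described. This is possible because the inductive construction of the data uses only cut-off functions and arbitrarily small perturbations.

For $s$ small, each of the finitely many chords under consideration, being non-degenerate, continues to a unique nearby chord. This holds whichever of the two families is used at each of its ends, and no other chords of these weights appear. When both ends use $\rho^s\bK$, the continuation of $y$ is $\rho^s(y)$.

We claim that, for $s$ small, the relevant structure constants are the same as for $s=0$, for all choices of the families. The boundary conditions are exact, so the energy of the solutions is uniformly bounded in terms of the actions of their asymptotics. By the maximum principle they stay in a fixed compact set. The rigid solutions for $s=0$ are regular and finite in number, so each persists uniquely, with its sign.

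Suppose there were further rigid solutions for a sequence $s_j\to0$. By Gromov--Floer compactness, a subsequence would converge to a possibly broken solution for $s=0$, without bubbles. An unbroken limit contradicts the uniqueness of the persisting solutions. A broken limit has a component of negative virtual dimension, which contradicts regularity. This proves the claim, and determines $\varepsilon$.

Fix $|s|<\varepsilon$, and write $P_0=P$ and $P_1=P^{(s)}$. For $i,j\in\{0,1\}$, let $\mathbf e_{ij},\mathbf h_{ij}\in\hom(P_i,P_j)$ have the same coefficients as $\mathbf e,\mathbf h$ on the continued generators. By the claim and \eqref{eq:unit}, the $\mathbf e_{ij}$ are closed and
\[\mu^2_{\mathrm{Tw}}(\mathbf e_{ji},\mathbf e_{ij})-\mathbf e_{ii}=\mu^1_{\mathrm{Tw}}(\mathbf h_{ii}).\]
The categories $\cW(\bK)$ and $\cW(\rho^s\bK)$ have identical structure constants, so $\mathbf e_{ii}$ represents the identity of $P_i$. Hence $\mathbf e_{01}$ is an isomorphism.

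Finally, all the structure constants here lie in $k$. Applying $\theta$ to the coefficients shows that $\theta\mathbf e_{01}$ is an isomorphism from $\theta P$ to $(\theta P)^{(s)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
Take $\varepsilon$ from Lemma \ref{lem:small}. Suppose that $\sigma_tP$ resolves $L_t=\rho^t(L)$ for some $t$, and let $|s|<\varepsilon$.

Transport by $\rho^s$ the data on $\bK\cup\{L_t\}$. By \eqref{eq:transport},
\[(\sigma_{s+t}P)^{(s)}\cong L_{s+t}\oplus L_{s+t}[1]\]
over $\rho^s\bK\cup\{L_{s+t}\}$. By Lemma \ref{lem:small} with $\theta=\sigma_{s+t}$, we also have $\sigma_{s+t}P\cong(\sigma_{s+t}P)^{(s)}$ over $\bK\sqcup\rho^s\bK$. The two choices of data agree on $\rho^s\bK$, so they extend to the union. Composing the two isomorphisms, we see that $\sigma_{s+t}P$ resolves $L_{s+t}$.

Since $\varepsilon$ does not depend on $t$, every real number is reached from $t=0$ in finitely many steps.
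\end{proof}

\section{Periodic Lagrangians}\label{sec:periodic}

We prove Theorem \ref{th:periodic} by applying Proposition \ref{prop:poly} to the coefficients of a resolution. This requires an automorphism of $\Lambda$ which detects non-exactness, and we construct it first. In Section \ref{sec:char} and Theorem \ref{th:retract}, the field $k$ is algebraically closed.

\subsection{Twisting by a character}\label{sec:char}

A homomorphism $\chi\colon\R\to k^\times$ defines $\theta_\chi\in\Aut(\Lambda/k)$ by
\[\theta_\chi\Big(\sum a_iq^{r_i}\Big)=\sum a_i\chi(r_i)q^{r_i}.\]
Since $\lambda$ is closed on a Lagrangian $L$, it also defines a local system $E_\chi$ on $L$. Its fibres are $k$, and its parallel transport along a path $\gamma$ is $\chi(\int_\gamma\lambda)$.

\begin{lem}\label{lem:char}
Let $L$ be a compact brane with trivial local system.
\begin{enumerate}
\item If $P$ resolves $L$, then $\theta_\chi P$ resolves $(L,E_\chi)$.
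\item If $L$ is not exact, there is $\chi$ such that $\dim H^*(L;E_\chi^\vee)<\dim H^*(L;k)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Use the same Floer data for $\bK\cup\{L\}$ and for $\bK\cup\{(L,E_\chi)\}$. By \eqref{eq:weight}, a solution contributing $\pm q^{r}$ to the first category contributes $\pm\chi(r)q^{r}$ to the second. So applying $\theta_\chi$ to coefficients is a strict semilinear isomorphism between the two categories. It sends $P$ to $\theta_\chi P$ and $L$ to $(L,E_\chi)$.

(2) The periods of $\lambda|_L$ form a non-zero finitely generated subgroup $\Gamma\subset\R$. Choose a surjection $m\colon\Gamma\to\Z$. For $t\in k^\times$, let $E_t$ be the local system with holonomy $\gamma\mapsto t^{m(\int_\gamma\lambda)}$.

The groups $H^j(L;E_t^\vee)$ are computed by specializing at $t$ a finite complex of free modules over a Laurent polynomial ring. For all but finitely many $t$, each differential has rank at least its rank at $t=1$. For such $t$ we have $\dim H^j(L;E_t^\vee)\leq\dim H^j(L;k)$ for all $j$. As $k$ is infinite, we may choose such a $t$ different from $1$. Then $H^0(L;E_t^\vee)=0$, because $L$ is connected and $E_t$ is non-trivial. So the total dimension drops.

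Finally, $k^\times$ is divisible. The homomorphism $r\mapsto t^{m(r)}$ therefore extends from $\Gamma$ to a homomorphism $\chi$ on $\R$, and $E_\chi\cong E_t$.
\end{proof}

\subsection{Proof of Theorem \ref{th:periodic}}

We prove a statement which does not mention the open-closed map.

\begin{thm}\label{th:retract}
Let $L$ be a compact brane with trivial local system, such that $\rho^s(L)$ is Hamiltonian isotopic to $L$ for some $s\neq0$. If $L$ is a retract of a twisted complex over a finite family $\bK$ of exact branes, then $L$ is exact.
\end{thm}

\begin{proof}
Choose a compactly supported Hamiltonian diffeomorphism $h$ such that $\psi=h\circ\rho^s$ preserves $L$. A conjugate of $h$ by the Liouville flow is Hamiltonian, so $\psi^n$ is the composition of $\rho^{ns}$ with a Hamiltonian diffeomorphism. Some power of $\psi$ acts trivially on the finite set of orientations and spin structures of $L$. After replacing $s$ by a multiple, we may thus assume that $\rho^{ns}(L)$ is Hamiltonian isotopic to $L$ as a brane, for all $n\in\Z$.

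By Lemma \ref{lem:retract}, some twisted complex $P$ resolves $L$. Denote its summands by $K_1[m_1],\dots,K_r[m_r]$ and its differential by $\sum_{j=1}^N c_jy_j$. Set $b=\dim H^*(L;k)$. By Proposition \ref{prop:flow}, $\sigma_{ns}P$ resolves $L$ for all $n$. Then \eqref{eq:rank} and Proposition \ref{prop:floer} (3) give
\begin{equation}\label{eq:2b}
\dim HW(\sigma_{ns}P,L)=2b\qquad\text{for all }n\in\Z.
\end{equation}

We now express these dimensions through polynomials. The module $\hom(-,L)$ over $\cW(\bK)$ has finite dimensional cohomology, since $L$ is compact. By homological perturbation, it is quasi-isomorphic to an $A_\infty$-module $\cM$ with every $\cM(K_i)$ finite dimensional. Let $C$ be the direct sum of the spaces $\cM(K_i[m_i])$, and $\ell=\dim_\Lambda C$. For $z\in\Lambda^N$, put $\delta(z)=\sum z_jy_j$ and define
\[D(z)\colon C\to C,\qquad D(z)v=\sum_{d\geq1}\mu_\cM^{d}\big(v,\delta(z),\dots,\delta(z)\big).\]
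The sum is finite because $\delta(z)$ is strictly triangular. So the entries of $D(z)$ are polynomials in $z$ with coefficients in $\Lambda$. For $\theta\in\Aut(\Lambda/k)$, the complex $(C,D(\theta c))$ computes $HW(\theta P,L)$, whence
\begin{equation}\label{eq:D}
\dim HW(\theta P,L)=\ell-2\rank D(\theta c).
\end{equation}

By \eqref{eq:2b} and \eqref{eq:D}, all the matrices $D(\sigma_{ns}c)$ have the same rank $R=\ell/2-b$. Thus the minors of size $R+1$ of $D(z)$ vanish at all the points $\sigma_{ns}c$. By Proposition \ref{prop:poly}, they vanish at $\theta c$ for every $\theta$. Using \eqref{eq:D} again,
\begin{equation}\label{eq:lower}
\dim HW(\theta P,L)\geq2b\qquad\text{for all }\theta\in\Aut(\Lambda/k).
\end{equation}

Suppose that $L$ is not exact, and take $\chi$ from Lemma \ref{lem:char} (2). Since $\theta_\chi P$ resolves $(L,E_\chi)$, formula \eqref{eq:rank} and Proposition \ref{prop:floer} (3) give
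\[\dim HW(\theta_\chi P,L)=2\dim H^*(L;E_\chi^\vee)<2b.\]
This contradicts \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:periodic}]
Non-degeneracy persists under extension of scalars, so we may assume $k$ algebraically closed. The group $\omega(\pi_2(X,L))$ is unchanged by Hamiltonian isotopies of $L$, and is multiplied by $e^s$ under $\rho^s$. It is thus a discrete subgroup of $\R$ invariant under multiplication by $e^{s}\neq1$, hence it is zero. So $L$ is a compact brane. By Proposition \ref{prop:floer} (4), it is a retract of a twisted complex of exact branes, and Theorem \ref{th:retract} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:damped}]
Let $\phi^t$ be the damped isotopy. Then $\rho^{\alpha t}\circ\phi^t$ is generated by the Hamiltonian $e^{\alpha t}H_t\circ\rho^{-\alpha t}$, which we may cut off away from the trace of $L$. This isotopy takes $L$ to $\rho^\alpha(L)$. Since $X$ is non-degenerate over $\Z/2$ \cite{CDGG,GPS}, Theorem \ref{th:periodic} shows that $L$ is exact.
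\end{proof}

\section{The torus bundle examples}\label{sec:examples}

It remains to find a periodic Lagrangian which is weakly exact but not exact. We will use the following observation. If $\pi_1(L)\to\pi_1(X)$ is injective, then $\pi_2(X)\to\pi_2(X,L)$ is onto, so the exact form $\omega$ vanishes on $\pi_2(X,L)$.

\subsection{Proof of Theorem \ref{th:main}}

The group $\langle A\rangle$ acts freely and properly on $\{p_1>0\}$, since it translates $\log p_1$, and it preserves $\lambda$. The function $w=p_1p_2$ is invariant. The coordinates $(x,\log p_1,w)$ identify $V_A$ with $M\times\R$, where $M$ is the mapping torus of $A$.

The Liouville flow is $\rho^s(x,p)=(x,e^sp)$, and it multiplies $w$ by $e^{2s}$. Hence $\{|w|\leq1\}$ is a Liouville domain, with completion $V_A$ and skeleton $\{w=0\}$. The substitution $p_1=2e^{z}\cosh t$, $p_2=2e^{-z}\sinh t$ puts the Liouville form in its usual shape
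\[\lambda=e^{t}\alpha_++e^{-t}\alpha_-,\qquad\alpha_\pm=e^zdx_1\pm e^{-z}dx_2 .\]

Let $T\subset V_A$ be the image of $\T^2\times\{(1,0)\}$. It is an embedded Lagrangian torus, hence orientable and spin, and it has three properties.
\begin{enumerate}
\item It is a fibre of $M\times\{0\}\to S^1$. So $\pi_1(T)$ injects into $\pi_1(V_A)$, and $\omega(\pi_2(V_A,T))=0$.
\item The form $\lambda|_T=dx_1$ is not exact.
\item The map $A$ sends $\T^2\times\{(e^\nu,0)\}$ onto $\T^2\times\{(1,0)\}$. So $\rho^\nu(T)=T$.
\end{enumerate}
By Theorem \ref{th:periodic}, $V_A$ is degenerate over every field. A Hochschild cycle over $\Z$ mapping to the unit would reduce to one over $\Z/2$, so $V_A$ is degenerate over $\Z$ as well. \qed

\subsection{Proof of Theorem \ref{th:all}}

Attach to the domain $\{|w|\leq1\}$ a Weinstein $1$-handle \cite{We} joining its two boundary components, and let $X_2$ be the completion. Its contact boundary is connected. The Liouville form is unchanged near $\{w=0\}$, so $T$ is still non-exact and $\rho^\nu(T)=T$. Since $X_2$ is homotopy equivalent to $M\vee S^1$, the group $\pi_1(T)$ injects into $\pi_1(X_2)$.

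For $n\geq2$, set
\[X_n=X_2\times T^*\T^{n-2},\qquad L=T\times0_{\T^{n-2}}.\]
Then $X_n$ is a Liouville manifold of dimension $2n$ with connected contact boundary. The torus $L$ is $\pi_1$-injective, non-exact and invariant under $\rho^\nu$. We conclude as for Theorem \ref{th:main}. \qed

\subsection{Further remarks}

\begin{rems}
\begin{enumerate}
\item In Theorem \ref{th:periodic}, the map $\rho^s$ cannot be replaced by an arbitrary conformally exact symplectic map. In the Weinstein manifold $T^*\T^2$, the map $A\circ\rho^\nu$ preserves the non-exact torus $\T^2\times\{(1,0)\}$. This map acts non-trivially on the exact category, so the analogue of Lemma \ref{lem:small} fails for it. Passing to the quotient $V_A$ removes that action.
\item Breen and Christian \cite{BrC} proved that $V_A\times\mathbb C$ is Weinstein. By contrast, the argument above shows that $V_A\times T^*S^1$ is degenerate.
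\end{enumerate}
\end{rems}

Our proof needs a closed Lagrangian with a periodic Liouville orbit, and we know of none for other Anosov flows.

\begin{Question}
Is the Liouville manifold of every oriented three-dimensional Anosov flow degenerate? In particular, is McDuff's example degenerate?
\end{Question}

\begin{thebibliography}{CDGG}

\bibitem[Ab]{Ab} M. Abouzaid, \emph{A geometric criterion for generating the Fukaya category}, Publ. Math. Inst. Hautes \'Etudes Sci. 112 (2010), 191--240.

\bibitem[AD]{AD} M. Abouzaid and L. Diogo, \emph{Monotone Lagrangians in cotangent bundles of spheres}, Adv. Math. 427 (2023).

\bibitem[AS]{AS} M. Abouzaid and P. Seidel, \emph{An open string analogue of Viterbo functoriality}, Geom. Topol. 14 (2010), 627--718.

\bibitem[AF]{AF} M.-C. Arnaud and J. Fejoz, \emph{Invariant submanifolds of conformal symplectic dynamics}, J. \'Ec. polytech. Math. 11 (2024).

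\bibitem[AHV]{AHV} M.-C. Arnaud, V. Humili\`ere and C. Viterbo, \emph{Higher dimensional Birkhoff attractors}, with an appendix by M. Zavidovique, arXiv:2404.00804.

\bibitem[BoC]{BoC} J. Bowden and V. Colin, \emph{On the finiteness of Anosov flows on $3$-manifolds via contact geometry}, arXiv:2609.03700.

\bibitem[BM]{BM} J. Bowden and T. Massoni, \emph{Topological invariance of Liouville structures for taut foliations and Anosov flows}, arXiv:2510.15325.

\bibitem[BrC]{BrC} J. Breen and A. Christian, \emph{Torus bundle Liouville domains are stably Weinstein}, preprint, 2021.

\bibitem[CDGG]{CDGG} B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini and R. Golovko, \emph{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem[CLMM]{CLMM} K. Cieliebak, O. Lazarev, T. Massoni and A. Moreno, \emph{Floer theory of Anosov flows in dimension three}, arXiv:2211.07453.

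\bibitem[Fl]{Fl} A. Floer, \emph{Morse theory for Lagrangian intersections}, J. Differential Geom. 28 (1988), 513--547.

\bibitem[Ga]{Ga} S. Ganatra, \emph{Symplectic cohomology and duality for the wrapped Fukaya category}, arXiv:1304.7312.

\bibitem[GPS]{GPS} S. Ganatra, J. Pardon and V. Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024), 499--635.

\bibitem[Ge]{Ge} H. Geiges, \emph{Examples of symplectic $4$-manifolds with disconnected boundary of contact type}, Bull. London Math. Soc. 27 (1995), 278--280.

\bibitem[Ka]{Ka} Y. B. Kartal, \emph{Iterations of symplectomorphisms and $p$-adic analytic actions on the Fukaya category}, preprint, 2020.

\bibitem[Mc]{Mc} D. McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. 103 (1991), 651--671.

\bibitem[Mi]{Mi} Y. Mitsumatsu, \emph{Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier 45 (1995), 1407--1421.

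\bibitem[RS]{RS} A. F. Ritter and I. Smith, \emph{The monotone wrapped Fukaya category and the open-closed string map}, Selecta Math. 23 (2017), 533--642.

\bibitem[Se02]{Se02} P. Seidel, \emph{Fukaya categories and deformations}, Proceedings of the ICM (Beijing, 2002), vol. II, 351--360.

\bibitem[Se08]{Se08} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem[Se14]{Se14} P. Seidel, \emph{Abstract analogues of flux as symplectic invariants}, M\'em. Soc. Math. Fr. 137 (2014).

\bibitem[We]{We} A. Weinstein, \emph{Contact surgery and symplectic handlebodies}, Hokkaido Math. J. 20 (1991), 241--251.

\end{thebibliography}

\end{document}
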